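\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\bP}{\boldsymbol\Phi}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\OS}{O_{\mathcal S}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Stability of small oscillons on the line]{Stability of small oscillons of the $\phi^4$ equation on the line up to the Segur--Kruskal time}
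\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the initial value problem (IVP) for the Klein--Gordon equation
\[
\p_t^2u-\p_x^2u+u+f(u)=0,\qquad x\in\R,\ t\in\R,
\]
where $f$ is analytic and satisfies two explicit inequalities, both valid for the $\phi^4$ model. In 1987 Segur and Kruskal predicted that the localized oscillations of amplitude $\e$ of that model, now called oscillons, last for a time $\exp((\sqrt3\pi+o(1))/\e)$.

We construct approximate breathers from profiles whose radius of spatial analyticity is almost $\pi/(2\e)$. We then prove that they are orbitally stable up to time $e^{\beta/\e}$ for every $\beta<\sqrt3\pi$, and that the perturbation satisfies an integrated local energy decay estimate on the same interval. The perturbation is an arbitrary element of $H^1\times L^2$ whose norm is at most a fixed power of $\e$. No symmetry, decay or spectral hypothesis is imposed.
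\end{abstract}
\maketitle

\section{Introduction}

This paper concerns small real solutions of the initial value problem (IVP)
\begin{equation}\label{KG}
\left\{\begin{array}{l}
\p_t^2u-\p_x^2u+u+f(u)=0,\quad x\in\R,\ t\in\R,\\
(u,\p_tu)(0)=\bu_0\in\cE:=H^1(\R)\times L^2(\R),
\end{array}\right.
\end{equation}
where $f(u)=\sum_{j\ge2}f_ju^j$ is real analytic near $0$. The main example is the $\phi^4$ equation $\p_t^2\phi-\p_x^2\phi+\frac12(\phi^3-\phi)=0$ near its vacuum: $u=\phi-1$ solves \eqref{KG} with $f(u)=\frac32u^2+\frac12u^3$.

Write $\bu=(u,u_t)$ and $W(u)=\frac12u^2+\int_0^uf$. The flow preserves the energy and the momentum
\[
H(\bu)=\int\Big[\frac12u_t^2+\frac12u_x^2+W(u)\Big]dx,\qquad P(\bu)=-\int u_tu_x\,dx .
\]
In particular, solutions that are small in $\cE$ are global.

The sine-Gordon equation has breathers, that is, localized time-periodic solutions. Dashen, Hasslacher and Neveu \cite{DHN} found a formal power series in the amplitude $\e$ for a breather of the $\phi^4$ equation. Segur and Kruskal \cite{SK} argued, by asymptotics beyond all orders, that this series does not represent a breather. It represents a state that loses energy at a rate of order $\exp(-\sqrt3\pi/\e)$, in the normalization used here. See \cite{FFHM} for refinements and numerical confirmation. These long-lived states are called \textbf{oscillons}, and they are widely studied in field theory and cosmology.

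The rigorous work closest to ours treats time-periodic solutions by spatial dynamics. Groves and Schneider \cite{GS} and Lu \cite{Lu} constructed pulses with exponentially small tails. For odd analytic $f$, Gomide, Guardia, Seara and Zeng \cite{GGSZ} found the size of the tails and proved that small single-bump breathers generically do not exist. For further restrictions on small breathers see \cite{KMM1,KM}. Cutting off the tails gives particular long-lived solutions of finite energy, but gives no control of their perturbations. Such control is provided by the Schr\"odinger approximation on the time scale $\e^{-2}$, see for instance \cite{KSM}. Stability for all time is known for the sine-Gordon breather, by integrability \cite{MP}, and exponentially long stability is known for breathers on lattices \cite{Ba}.

Two questions are left by these results. Does the $\phi^4$ oscillon survive a general perturbation of polynomial size for an exponentially long time? If it does, can one reach the exponent of Segur and Kruskal? We answer both affirmatively.

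Our argument resembles the way in which Figueira and Panthee \cite{FP}, following Selberg and da Silva \cite{SS}, trade radius of analyticity for time. They work in the Gevrey spaces $G^{\sigma,s}$, with norm $\|\langle\xi\rangle^se^{\sigma|\xi|}\widehat u\|_{L^2}$. They find a quantity that is conserved up to an error governed by $\sigma$, and they repeat a local estimate until the errors add up. We prove an almost conservation law for the energy of the radiation around an oscillon. The error will be governed by the radius of analyticity of the oscillon profile.

To state the results, set
\begin{equation}\label{gG}
g=\tfrac{10}3f_2^2-3f_3,\qquad \Gamma=22f_2^2f_3-3f_3^2-28f_2f_4+10f_5 .
\end{equation}
For the $\phi^4$ equation, $g=6$ and $\Gamma=24$. Let $k_*=\sqrt8$ if $f$ is odd and $k_*=\sqrt3$ otherwise. We write
\[
Q=\sech,\qquad \mu=\sqrt{2/g},\qquad \omega=\omega_\e=\sqrt{1-\e^2},\qquad X=\e x .
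\]
A function is $\OS(\e^j)$ if each seminorm $\sup\langle X\rangle^M|\p_\theta^a\p_X^b\,\cdot\,|$ of it is $O(\e^j)$.

\begin{theorem}\label{profile}
Let $g>0$, $0<\sigma<\frac\pi2$ and $0<k<k_*$. For small $\e>0$ there is a real function $\Phi_\e(\theta,x)$ which is smooth in $(\e,\theta,x)$, $2\pi$-periodic in $\theta$, even in $\theta$ and in $x$, and supported in $|x|\le2\e^{-4}$, with the following properties. For all $j,a,b\ge0$,
\[
(\e\p_\e)^j\big[\Phi_\e-2\mu\e Q(\e x)\cos\theta\big]=\OS(\e^2),\qquad
|(\e\p_\e)^j\p_\theta^a\p_x^bR_\e|\le C_{j,a,b}\,e^{-\sigma k/\e},
\]
where $R_\e=(\omega^2\p_\theta^2-\p_x^2+1)\Phi_\e+f(\Phi_\e)$.
\end{theorem}

Translations and Lorentz boosts produce a four-parameter family. For $p=(\alpha,v,\theta,y)$ and $\gamma=(1-v^2)^{-1/2}$, put
\[
\Phi_p(x)=\Phi_\alpha\big(\theta-\omega_\alpha\gamma v(x-y),\gamma(x-y)\big),\quad
V(p)=\Big(0,0,\frac{\omega_\alpha}\gamma,v\Big),\quad
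\bP_p=(\Phi_p,V\cdot\p_p\Phi_p).
\]
Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $N$ with the following property. Let $g>0$, $\Gamma>0$ and $0<\beta<\pi k_*$. Choose $\sigma,k$ in Theorem \ref{profile} with $2\sigma k>\beta$. If $\e$ is small enough and
\[
\delta:=\|\bu_0-\bP_{(\e,0,0,0)}\|_{\cE}\le\e^{2N},
\]
then there is a $C^1$ path $p(t)=(\alpha,v,\theta,y)(t)$ such that, for $0\le T\le e^{\beta/\e}$, the solution of \eqref{KG} satisfies
\begin{multline}\label{main-est}
\sup_{0\le t\le T}\Big(\|\bu(t)-\bP_{p(t)}\|_{\cE}+|\alpha(t)-\e|+|v(t)|\Big)
+\Big(\int_0^T\|\bu(t)-\bP_{p(t)}\|^2_{\cE(|x-y(t)|\le\e^{-4})}dt\Big)^{\frac12}\\
\le\e^{-N}\big(\delta+\sqrt{1+T}\,e^{-\sigma k/\e}\big)\le2\e^N .
\end{multline}
\end{theorem}

Negative times follow by reversibility. For the $\phi^4$ equation we obtain, for any $\beta<\sqrt3\pi$ and all data in a ball of radius $\e^{2N}$ of the energy space,
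\[
\sup_x\Big|\phi(t,x)-1-\frac{2\e}{\sqrt3}\sech\big(\e(x-y(t))\big)\cos\theta(t)\Big|\le C\e^2,\qquad |t|\le e^{\beta/\e}.
\]
The integral in \eqref{main-est} shows in addition that, locally and in time average, these solutions relax to the oscillon family with an exponentially small error. To our knowledge, stability under perturbations of polynomial size was not known for this equation even up to times given by arbitrary powers of $1/\e$.

The proof rests on an almost conserved quantity. If $\mathsf A_n$ is the energy of $\bu-\bP_p$ averaged over the $n$-th time step, then, apart from a term that can be absorbed,
\begin{equation}\label{alm}
\mathsf A_n\le C\mathsf A_0+n\,\e^{-C}e^{-2\sigma k/\e};
\end{equation}
see Proposition \ref{ACL}. Here $\sigma$ is limited by the poles of $Q$, and $k$ by the first radiating harmonic.

There are three obstacles to \eqref{alm}. First, on the line a quadratic nonlinearity cannot be treated by Strichartz estimates, and the radiation may itself contain smaller oscillons. We use instead the virial method of Kowalczyk, Martel and Mu\~noz \cite{KMM2}, in a moving frame as in \cite{KMMV}. We combine it with a smoothing estimate, as Cuccagna and Maeda do in \cite{CM}. Second, the linearized equation is time-periodic, and its limit as $\e\to0$ has a threshold resonance. The condition $\Gamma>0$ removes the resonance without creating an internal mode. For Schr\"odinger solitons this mechanism is known from \cite{PKA,Ma}. Third, a time-periodic potential can feed energy into the radiation. We show that the energy gained is at most $C\e$ times the momentum flux, which the virial estimate controls.

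\begin{remark}
We prove a lower bound on the lifetime, with the predicted exponent. We do not prove the matching upper bound or the logarithmic decay predicted in \cite{SK} for later times. The case $\Gamma\le0$ is not covered. Note that $\Gamma=0$ for the two integrable models $W'(u)=\sin u$ and $W'(u)=\frac13(e^{2u}-e^{-u})$.
\end{remark}

Section \ref{S2} constructs the profiles. Section \ref{S3} contains the estimates for the linearized equation. The almost conserved quantity is obtained in Section \ref{S4}, and Section \ref{S5} uses it to prove Theorem \ref{main}.

\section{Preliminaries and analytic profiles - Proof of Theorem \ref{profile}}\label{S2}

Constants $C$ do not depend on $\e$. The letter $K$ stands for $\e^{-m}$, where $m$ is an absolute constant that may change from line to line. We fix an even $\chi\in C_0^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and we set
\[
r=e^{-\sigma k/\e},\qquad B=4\e^{-4},\qquad L_+=-\p_X^2+1-6Q^2,\qquad L_-=-\p_X^2+1-2Q^2 .
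\]
The bounded solutions of $L_+Y=0$ and $L_-Y=0$ are the multiples of $Q'$ and $Q$, respectively. A subscript $n$ on a periodic function denotes its coefficient of $e^{in\theta}$.

\begin{proof}[Proof of Theorem \ref{profile}]
Fix $\sigma_1\in(\sigma,\frac\pi2)$. Let $\mathcal G$ be the Banach algebra of even functions that are continuous on $|\im X|\le\sigma_1$, holomorphic inside and real on $\R$, with norm $\sup e^{\sqrt{|\re X|}}|a(X)|$. It embeds in $G^{\sigma,s}$ for all $s$. Let $\mathcal G_2=\{a:a,a''\in\mathcal G\}$. The operator $1-\p_X^2:\mathcal G_2\to\mathcal G$ is invertible. Multiplication by $Q^2$ is compact between these spaces by the Arzel\`a--Ascoli theorem. Since $Q'$ is odd, $L_+:\mathcal G_2\to\mathcal G$ is invertible.

Let $\mathcal A$ be the Banach algebra of series $U=\sum U_ne^{in\theta}$ with $U_n=U_{-n}$, with norm $\sum e^{|n|}\|U_n\|_{\mathcal G}$. If $f$ is odd, we work in the subspace of odd harmonics, which $f$ preserves. Choose an even cut-off $\chi_k$ of Gevrey order $2$, equal to $1$ on $[-k,k]$ and supported in $(-k_*,k_*)$. For $n\ne\pm1$ define
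\[
\mathcal K_n=\chi_k(D_x)\,(1-n^2\omega^2-\p_x^2)^{-1}.
\]
For small $\e$ we have $|1-n^2\omega^2+\xi^2|\ge\langle n\rangle^2/C$ on a complex neighbourhood of the support of $\chi_k$. So, in the variable $X$, the kernel of $\mathcal K_n$ is even and bounded by $C\e^{-1}\exp(-\sqrt{|X|/\e}/C)$ uniformly in $n$. The same holds after applying $(\e\p_\e)^j$. Hence these operators are uniformly bounded on $\mathcal G$. By Taylor's formula, $(\e\p_\e)^j[\mathcal K_n-(1-n^2)^{-1}]$ has norm $O(\e^2)$ from $\mathcal G_2$ to $\mathcal G$.

Given $a$ in a bounded set of $\mathcal G_2$, the contraction principle in $\mathcal A$ solves
\begin{equation}\label{fix}
U_{\pm1}=\e\mu a,\qquad U_n=-\mathcal K_nf(U)_n\quad(n\ne\pm1).
\end{equation}
The solution has $U_0=-2f_2\e^2\mu^2a^2+O(\e^3)$ and $U_{\pm2}=\frac13f_2\e^2\mu^2a^2+O(\e^3)$, and the remaining harmonics are $O(\e^3)$. The equation for the first harmonic, $\e^2(1-\p_X^2)U_1+f(U)_1=0$, becomes
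\[
(1-\p_X^2)a-2a^3=O(\e)\quad\text{in }\mathcal G .
\]
All these error bounds persist under differentiation in $a$ and under $\e\p_\e$. The implicit function theorem gives a solution $a=a_\e$ with $(\e\p_\e)^j(a_\e-Q)=O(\e)$.

The residual of $U(\theta,\e x)$ is $\sum_{n\ne\pm1}(1-\chi_k(D_x))f(U)_ne^{in\theta}$. It contains only $X$-frequencies above $k/\e$. By the embedding in $G^{\sigma,s}$ it is $O(r)$, and by Cauchy's estimates so are its derivatives. Finally put $\Phi_\e=\chi(\e^4x)U(\theta,\e x)$. This changes $U$ only for $|X|\ge\e^{-3}$, where $U$ and its derivatives are $O(\exp(-\frac12\e^{-3/2}))$.
\end{proof}

We record some consequences. Write \eqref{KG} as $\dot\bu=\mathcal X(\bu)$ and let $\Omega(\mathbf a,\mathbf b)=\int(a_1b_2-a_2b_1)dx$. Then $dH=\Omega(\mathcal X(\bu),\cdot)$ and $dP=\Omega(-\p_x\bu,\cdot)$, and $D\mathcal X$ is skew with respect to $\Omega$. Let $R_p$ be obtained from $R_\alpha$ in the same way as $\Phi_p$ from $\Phi_\alpha$. By Lorentz invariance, and then by differentiation in $p_j$,
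\begin{align}
V\cdot\p_p\bP_p&=\mathcal X(\bP_p)+(0,R_p),\label{flow}\\
V\cdot\p_p\p_j\bP_p&=D\mathcal X(\bP_p)\p_j\bP_p+(0,\p_jR_p)-\p_jV\cdot\p_p\bP_p .\label{dflow}
\end{align}
For $|\alpha-\e|+|v|\le\e^2$, the functions $\Phi_p$ and $R_p$ are supported in $|x-y|\le\frac34B$. Their derivatives of order at most $5$ in $(p,x)$ are bounded by $K$ and $Kr$, respectively. At $p=(\e,0,\theta,0)$ we have, up to errors $\OS(\e)$,
\begin{equation}\label{tangent}
\begin{aligned}
\p_\alpha\bP&=2\mu(Q+XQ')(\cos\theta,-\sin\theta),&\quad \e^{-1}\p_\theta\bP&=-2\mu Q(\sin\theta,\cos\theta),\\
\p_v\bP&=2\mu XQ(\sin\theta,\cos\theta),& \e^{-2}\p_y\bP&=-2\mu Q'(\cos\theta,-\sin\theta).
\end{aligned}
\end{equation}
The vectors in the first row are even in $x$, those in the second row are odd, and
\begin{equation}\label{sympl}
\Omega(\p_\theta\bP,\p_\alpha\bP)=4\mu^2+O(\e),\qquad\Omega(\p_y\bP,\p_v\bP)=4\mu^2\e+O(\e^2).
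\end{equation}
Thus the matrix $\Omega(\p_i\bP,\p_j\bP)$ has an inverse bounded by $K$.

We also need the two-scale expansion of \eqref{KG} one order beyond the cubic Schr\"odinger equation. Let $a,b$ be smooth functions of $(\mathsf t,X)=(\e^2t,\e x)$, and let $D=-i\p_{\mathsf t}$. Define $\cU[a,b]=\sum_{|n|\le4}\cU_ne^{in\omega t}$ by
\begin{align*}
\cU_0&=-2f_2\e^2ab+\e^4\big(-2f_2\p_X^2(ab)+d_0a^2b^2\big),&\cU_1&=\e a,\\
\cU_2&=\tfrac13f_2\e^2a^2+\e^4\big(\tfrac19f_2(4-4D-\p_X^2)a^2+d_2a^3b\big),&\cU_3&=d_3\e^3a^3,\quad\cU_4=d_4\e^4a^4 .
\end{align*}
The coefficient $\cU_{-n}$ is obtained from $\cU_n$ by the exchange $a\leftrightarrow b$, $D\to-D$. We take
\[
d_3=\tfrac1{12}f_2^2+\tfrac18f_3,\quad d_0=-\tfrac{38}9f_2^3+10f_2f_3-6f_4,\quad d_2=-\tfrac7{18}f_2^3-\tfrac54f_2f_3+\tfrac43f_4,
\]
and we choose $d_4$ to cancel the fourth harmonic at order $\e^4$. On the $n$-th harmonic, $\p_t^2-\p_x^2+1$ acts as $1-(n\omega+\e^2D)^2-\e^2\p_X^2$. Substitute $\cU[\mu a,\mu b]$ in the left side of \eqref{KG}. The harmonics $n\ne\pm1$ are then $O(\e^5)$, and the first harmonic is
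\begin{equation}\label{twoscale}
\mu\e^3\Big[(1-2\omega D-\e^2D^2-\p_X^2)a-2a^2b+\e^2\sum_{j=1}^3s_j\cN_j(a,b)\Big]+O(\e^6),
\end{equation}
where
\begin{gather*}
\cN_1=a\,\p_X^2(ab),\quad\cN_2=b\,(4-4D-\p_X^2)a^2,\quad\cN_3=a^3b^2,\qquad
s_1=-\frac{8f_2^2}g,\quad s_2=\frac{4f_2^2}{9g},\quad s_3=\frac{4\nu}{g^2},\\
\begin{aligned}
\nu&=2f_2(d_0+d_2)+(\tfrac23f_2^2+3f_3)d_3+\tfrac{26}3f_2^2f_3-\tfrac{56}3f_2f_4+10f_5\\
&=-\tfrac{55}6f_2^4+\tfrac{53}2f_2^2f_3+\tfrac38f_3^2-28f_2f_4+10f_5 .
\end{aligned}
\end{gather*}
The remainders are analytic functions of $a$, $b$ and finitely many of their derivatives, and they are at least quadratic.

By Taylor's formula, $1-\chi_k(D_x)$ is $O(\e^M)$ for every $M$ from $\mathcal G$ to the same space on a narrower strip. On such a strip, $\cU[\mu a_\e,\mu a_\e]$ therefore solves \eqref{fix} up to $O(\e^5)$. The contraction property, \eqref{twoscale} and the invertibility of $L_+$ give
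\begin{equation}\label{expand}
\Phi_\e=\cU[\mu a_\e,\mu a_\e]+\OS(\e^5),\quad a_\e=Q+\e^2Q_1+\OS(\e^3),\quad L_+Q_1=-\sum s_j\cN_j(Q,Q).
\end{equation}

\section{Linear estimates}\label{S3}

From now on $g>0$ and $\Gamma>0$. Let $q=f'(\Phi_\e)$ and
\[
L=\p_t^2-\p_x^2+1+q(\omega t,x),\qquad
\varpi[z](t)=\big(\Omega((z,z_t),\p_j\bP_{(\e,0,\omega t,0)})\big)_{j=1}^4 .
\]
The coefficients $q_n=q_{-n}$ are real, and $q=4f_2\mu\e Q\cos\theta+\OS(\e^2)$. Up to $\OS(\e^3)$,
\begin{equation}\label{qn}
q_0=(6f_3-4f_2^2)\mu^2\e^2Q^2,\qquad q_2=(3f_3+\tfrac23f_2^2)\mu^2\e^2Q^2 .
\end{equation}

The potential couples the time frequencies $\tau_n=\lambda+n\omega$. By complex conjugation it is enough to consider
\[
0\le\re\lambda\le\omega/2,\qquad-10^{-2}\le\im\lambda\le0 .
\]
Put $\kappa_n=(1-\tau_n^2)^{1/2}$ with $\re\kappa_n\ge0$, and $k_n=((\re\tau_n)^2-1)_+^{1/2}$. Then $k_0=k_{-1}=0$, and $k_n\ge1$ for $|n|\ge2$. For a sequence $z=(z_n(x))$ set
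\[
(qz)_n=\sum_mq_{n-m}z_m,\qquad(\mathcal L_\lambda z)_n=(-\p_x^2+\kappa_n^2)z_n+(qz)_n,
\]
and define the norms
\[
\|z\|_p=\Big(\sum_n\|z_n\|_{L^p_x}^2\Big)^{1/2},\qquad\|z\|_*=\|\langle\e x\rangle^{-2}z\|_\infty .
\]
Let $\varpi_\lambda(z)$ be the coefficient of $e^{i\lambda t}$ in $\varpi[\sum z_ne^{i\tau_nt}]$.

In Lemma \ref{high} and Proposition \ref{resolvent} we assume that $\lambda\ne\lambda_0:=1-\omega$, that $z\in\ell^2H^1$ and that $F=\mathcal L_\lambda z$ has $\|F\|_1<\infty$. We write $h=qz$. Then
\begin{equation}\label{rep}
z_n=\mathcal R_n(F_n-h_n),\quad\mathcal R_n=\frac{e^{-\kappa_n|x|}}{2\kappa_n}*,\qquad\|h\|_1+\e^{-1}\|h\|_\infty\le C\|z\|_* .
\end{equation}
If $\kappa_n$ is imaginary, this holds for either sign of $\kappa_n$, because $z_n\in L^2$ forces the Fourier transform of $F_n-h_n$ to vanish at $\pm k_n$.

The first lemma shows that the radiating harmonics are almost decoupled from the others.

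\begin{lemma}\label{high}
For every $M\ge1$ and small $\e$,
\begin{align}
\|(z_n)_{n\ne\pm1}\|_\infty&\le C(\e\|z\|_*+\|F\|_1),\label{high1}\\
\Big(\sum_{|n|\ge2,\,\pm}|\widehat{h_n}(\pm k_n)|^2\Big)^{1/2}&\le C_M(\e\|F\|_1+\e^M\|z\|_*).\label{high2}
\end{align}
\end{lemma}

\begin{proof}
Let $\tilde q=\chi(D_x/\sqrt\e)q$ and $\tilde F=F-(q-\tilde q)z$. Since $q-\tilde q=\OS(\e^{M+1})$, we have $\|\tilde F\|_1\le C\mathfrak e$, where $\mathfrak e=\|F\|_1+\e^M\|z\|_*$. Fix $\rho\in(0,1]$, on which constants may depend. Put
\[
z^\rho=(1-\chi(D_x/\rho))z,\qquad\tilde h=\tilde qz^{\rho/20},\qquad\mathfrak z=\|z^{\rho/20}\|_* .
\]
On the frequencies $|\xi|\ge\rho/5$ we have $\tilde qz=\tilde h$, and so $z_n=\mathcal R_n(\tilde F_n-\tilde h_n)$ there.

Call symbols $m_n$ elliptic if they are uniformly bounded in $C^2$ and supported where $|\xi|\ge\rho/5$ and $||\xi|-k_n|\ge\rho/10$. We have $|\xi^2+\kappa_n^2|\ge|\xi^2-k_n^2|$. Hence $m_n/(\xi^2+\kappa_n^2)$ and its first two derivatives are $O(\langle|\xi|-k_n\rangle^{-2})$, and the kernel of $m_n(D_x)\mathcal R_n$ is $O(\langle x\rangle^{-2})$. It follows that
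\begin{equation}\label{ell}
(m_n(D_x)z_n)=z'+z'',\qquad\|z'\|_1+\|z'\|_\infty\le C\mathfrak e,\qquad\|z''\|_\infty\le C\e\mathfrak z .
\end{equation}

Let $\Pi_n$ have symbol $\chi(10(|\xi|-k_n)/\rho)$ if $k_n\ge\rho/2$, and let $\Pi_n=0$ otherwise. We claim that
\begin{equation}\label{shell}
\|(\Pi_n\tilde h_n)\|_1\le C\e(\mathfrak z+\mathfrak e).
\end{equation}
The harmonics $\tilde q_j$ with $j\ne\pm1$ are $\OS(\e^2)$ and contribute $C\e\mathfrak z$. In $\Pi_n(\tilde q_{\pm1}z^{\rho/20}_{n\mp1})$ only the frequencies $||\xi|-k_n|\le\rho/4$ of $z_{n\mp1}$ occur. They are elliptic for the index $n\mp1$, because $|k_n-k_{n\mp1}|\ge\min(k_n,\omega)\ge\rho/2$. Now \eqref{ell} and the bounds $\|\tilde q_1\|_{L^\infty}\le C\e$, $\|\tilde q_1\|_{L^1}\le C$ give \eqref{shell}.

Apply \eqref{ell} to $(1-\Pi_n)z_n^\rho$. Apply \eqref{shell} and $|\kappa_n|\ge k_n$ to $\Pi_nz^\rho_n$. This gives
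\[
\|z^\rho\|_*\le\|z^\rho\|_\infty\le C(\e\|z^{\rho/20}\|_*+\mathfrak e).
\]
We iterate $M$ times and use $\|z^{\rho'}\|_*\le C_{\rho'}\|z\|_*$ at the last step. The result is $\|z^\rho\|_\infty\le C\mathfrak e$ for each fixed $\rho$. Then \eqref{shell} gives \eqref{high2}. For $n\ne\pm1$ the kernel of $\chi(4D_x)\mathcal R_n$ is $O(\langle x\rangle^{-2})$, so \eqref{rep} bounds $z_n-z_n^{1/4}$ and gives \eqref{high1}.
\end{proof}

The harmonics $\pm1$ are governed by the linearized cubic Schr\"odinger equation, whose solutions are explicit \cite{Kaup}. Let $\Psi=(\Psi_+,\Psi_-)=(1-Q^2,-Q^2)$.

\begin{lemma}\label{ode}
Let $\varkappa_+^2+\varkappa_-^2=2$, $\re\varkappa_\pm\ge0$ and $\varkappa_-\ne0$. Suppose that $Y\ne0$ solves
\begin{equation}\label{limit}
-Y_\pm''+\varkappa_\pm^2Y_\pm=Q^2(4Y_\pm+2Y_\mp),\qquad\lim_{|X|\to\infty}\big(Y_\pm'+\sgn(X)\varkappa_\pm Y_\pm\big)=0 .
\end{equation}
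Then either $\varkappa_\pm=1$ and $Y\in\operatorname{span}\{(Q,-Q),(Q',Q')\}$, or $\varkappa_+=0$ and $Y\in\mathbb C\Psi$.
\end{lemma}

\begin{proof}
If one of $\varkappa_\pm$ equals $1$, then both do, $Y$ is bounded and $L_\pm(Y_+\pm Y_-)=0$. Suppose not. Differentiation shows that the system is solved by
\[
e^{sX}\big((\tanh X-s)^2,-Q^2\big),\ \ s=\pm\varkappa_+,\qquad
e^{sX}\big(-Q^2,(\tanh X-s)^2\big),\ \ s=\pm\varkappa_- .
\]
As $X\to+\infty$, the boundary expression in \eqref{limit} tends to zero for $s=-\varkappa_\pm$. For $s=\varkappa_\pm$ it equals $e^{\varkappa_\pm X}(2\varkappa_\pm(1-\varkappa_\pm)^2\mathbf e_\pm+o(1))$, where $\mathbf e_\pm$ are the coordinate vectors. At $-\infty$ the roles are reversed. So, if $\varkappa_+\ne0$, a linear combination satisfying the boundary conditions has all its coefficients zero. In particular the four solutions form a basis, and $Y=0$.

If $\varkappa_+=0$, replace the first pair by $\Psi$ and by the $s$-derivative at $s=0$. The boundary expression of the latter tends to $\mathbf e_+$. The same argument leaves only $\Psi$.
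\end{proof}

Next we compute what happens to the resonance $\Psi$ at the following order.

\begin{lemma}\label{test}
There is $Z=(Z_n)_{|n|\le4}$, with $Z_{\pm1}=\Psi_\pm$ and $Z_n=\OS(\e)$ for $n\ne\pm1$, such that
\[
\sum_{n\ne\pm1}(\mathcal L_{\lambda_0}Z)_ne^{in\theta}=\OS(\e^4),\qquad(\mathcal L_{\lambda_0}Z)_{\pm1}=\e^4\mathcal M_\pm+\OS(\e^5).
\]
Here $\mathcal M_\pm$ are Schwartz functions independent of $\e$, and
\[
\Gamma_1:=\int(\mathcal M_+\Psi_++\mathcal M_-\Psi_-)\,dX=\frac{16\,\Gamma}{9g^2}.
\]
\end{lemma}

\begin{proof}
Differentiate $\cU[\mu a,\mu b]$ at $a=b=a_\e$ in the direction $(\e\mu)^{-1}\Psi e^{i\lambda_0t}$, and call the result $\sum Z_ne^{i(\lambda_0+n\omega)t}$. On this direction $D$ acts as $\lambda_0/\e^2=\frac12+O(\e^2)$. We differentiate \eqref{twoscale} and the other harmonics in the same way, and use \eqref{expand}. At $\lambda_0$ we have $\kappa_1=0$ and $\kappa_{-1}^2=2\e^2-\frac12\e^4+O(\e^6)$. The terms of order $\e^2$ cancel because $\Psi$ solves \eqref{limit}. This proves the expansions.

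There are three contributions to $\Gamma_1$. We evaluate them with $Q'^2=Q^2-Q^4$ and $\int Q^{2j}=2,\frac43,\frac{16}{15},\frac{32}{35}$ for $j=1,\dots,4$. The first comes from $\kappa_{-1}^2$ and equals $-\frac12\int Q^4=-\frac23$.

The second comes from $Q_1$. Put $Q_*=-6Q-4XQ'+4Q^3$, so that $L_+Q_*=8(Q-3Q^3+3Q^5)$. This contribution is
\[
-8\int QQ_1(\Psi_+^2+\Psi_+\Psi_-+\Psi_-^2)=-\int Q_1L_+Q_*=\sum s_j\int\cN_j(Q,Q)Q_* .
\]
The functions $\cN_j(Q,Q)$ are $4Q^3-6Q^5$, $6Q^5$ and $Q^5$. Since $\int Q^3Q_*=-\frac{12}5$ and $\int Q^5Q_*=-\frac{128}{63}$, the sum is $\frac{272}{105}s_1-\frac{256}{21}s_2-\frac{128}{63}s_3$.

The third comes from linearizing the $\cN_j$. The coefficients of $s_1,s_2,s_3$ are
\begin{gather*}
\int\Big[(Q^2)''(\Psi_+^2+\Psi_-^2)-\big((Q\Psi_++Q\Psi_-)'\big)^2\Big]=-\frac{114}{35},\\
\int\Big[12Q^4\Psi_+\Psi_-+4Q^2\Psi_+^2+12Q^2\Psi_-^2+2\big((Q\Psi_+)'\big)^2+2\big((Q\Psi_-)'\big)^2\Big]=\frac{340}{21},\\
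\int Q^4(3\Psi_+^2+4\Psi_+\Psi_-+3\Psi_-^2)=\frac{52}{21}.
\end{gather*}
Adding up,
\[
\Gamma_1=-\frac23-\frac23s_1+4s_2+\frac49s_3=\frac{16}{9g^2}\Big(\nu+4f_2^2g-\frac38g^2\Big)=\frac{16\,\Gamma}{9g^2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{resolvent}
For small $\e$, uniformly in $\lambda$, we have $\|z\|_*\le C\big(\e^{-3}\|F\|_1+\e|\varpi_\lambda(z)|\big)$.
\end{proposition}

\begin{proof}
Otherwise there are $\e\to0$, $\lambda$ and $z$ with $\|z\|_*=1$, $\|F\|_1=o(\e^3)$ and $\e\varpi_\lambda(z)\to0$. We work in the variable $X$ and pass to subsequences freely. By \eqref{high1}, $\|(z_n)_{n\ne\pm1}\|_\infty\le C\e$. Hence $\e^{-2}|h_{\pm1}|\le C_M\langle X\rangle^{-M}$ for all $M$. Also $\e^{-2}F_n=o(\e^2)$ in $L^1_X$. Put $\varkappa^\e_\pm=\kappa_{\pm1}/\e$. From \eqref{rep},
\begin{equation}\label{bc}
|z_{\pm1}'|+|\varkappa^\e_\pm z_{\pm1}|\le C,\qquad
|z_{\pm1}'+\sgn(X)\varkappa^\e_\pm z_{\pm1}|\le C_M\langle X\rangle^{-M}+o(\e^2).
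\end{equation}

We have $(\varkappa_\pm^\e)^2=1-\e^{-2}\lambda(\lambda\pm2\omega)$. If $|\lambda|/\e^2\to\infty$, then both $|\varkappa^\e_\pm|\to\infty$, and $\|z\|_*\to0$, which is false. So $\lambda=O(\e^2)$, and $\varkappa_\pm^\e$ converge to numbers $\varkappa_\pm$ as in Lemma \ref{ode}. By \eqref{bc}, $z_{\pm1}\to Y_\pm$ locally uniformly, with $|z_{\pm1}|\le C\langle X\rangle$. Since $\|z\|_*=1$, it follows that $Y\ne0$.

The equations with $n=0,\pm2$ give the weak-$*$ limits
\[
\e^{-1}z_0\rightharpoonup-2f_2\mu Q(Y_++Y_-),\qquad\e^{-1}z_{\pm2}\rightharpoonup\tfrac23f_2\mu QY_\pm .
\]
With \eqref{qn} we get $\e^{-2}h_{\pm1}\rightharpoonup-Q^2(4Y_\pm+2Y_\mp)$, so $Y$ solves \eqref{limit}. By \eqref{tangent}, the $\alpha$ and $v$ components of $\e\varpi_\lambda(z)\to0$ give
\[
\int(Q+XQ')(Y_+-Y_-)=\int XQ(Y_++Y_-)=0 .
\]
This excludes the first alternative in Lemma \ref{ode}. Thus $\varkappa_+^\e\to0$, and after multiplying $z$ by a constant we have $Y=\Psi$.

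Let $d=|\varkappa^\e_+|+\e^2$ and $X_0=d^{-1/4}$. Integrating the second inequality in \eqref{bc} from a large fixed $|X|$ to $X_0$ shows that $z_1(\pm X_0)\to1$. The same inequality then gives $z_1'(\pm X_0)=\mp\varkappa_+^\e+o(d)$.

Multiply $\e^{-2}(\mathcal L_\lambda z)_n=\e^{-2}F_n$ by $Z_n$, sum in $n$ and integrate over $|X|\le X_0$. The right side is $o(\e^2)$. Since $|\lambda-\lambda_0|\le C\e^2d^2$, replacing $\lambda$ by $\lambda_0$ costs $O(d^2X_0^2)=o(d)$. We move $\mathcal L_{\lambda_0}$ onto $Z$, using $q_n=q_{-n}$. By Lemma \ref{test} the resulting integral is $\e^2\Gamma_1+o(\e^2)$. One boundary term is
\[
-[\Psi_+z_1']_{-X_0}^{X_0}=2\varkappa_+^\e+o(d).
\]
The others are $O(X_0^{-M})=o(d)$, because $\Psi_+'$, $\Psi_-$ and $\e^{-1}Z_n$ for $n\ne\pm1$ decay rapidly, and $|z_n'|\le C/\e$ by \eqref{rep}. Therefore
\[
2\varkappa_+^\e+\e^2\Gamma_1=o(|\varkappa_+^\e|+\e^2).
\]
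This is impossible, since $\re\varkappa^\e_+\ge0$ and $\Gamma_1>0$.
\end{proof}

We now return to the time variable. The factor $\e$ in \eqref{gain} below is what allows the nonlinear argument to close.

\begin{proposition}\label{spacetime}
Let $z(t,x)$ be real, $0\le s\le10^{-2}$ and $e^{-st}z\in H^1(\R^2)$. Then
\begin{equation}\label{smooth}
\|e^{-st}(z,z_t)\|_{L^2_t\cE(|x|\le2B)}\le K\big(\|e^{-st}Lz\|_{L^1_xL^2_t}+\|e^{-st}\varpi[z]\|_{L^2_t}\big).
\end{equation}
If $z\in H^1(\R^2)$ and $Lz=F^0+F^1$ with $F^0=0$ for $|x|\le B$, then
\begin{equation}\label{gain}
\Big|\iint\p_tq\;z^2\,dx\,dt\Big|\le C\e\|F^0\|_{L^1_xL^2_t}^2+K\big(\|F^1\|^2_{L^1_xL^2_t}+\|\varpi[z]\|_{L^2_t}^2\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $z_n$ be the Fourier transform of $z$ in time, evaluated at $\tau_n$ with $\im\lambda=-s$. By \eqref{rep}, $\|(\p_xz_n)\|_\infty+\|(\tau_nz_n)_{|n|\ge2}\|_\infty\le C(\|F\|_1+\|z\|_*)$. We apply Proposition \ref{resolvent}, square, and integrate in $\re\lambda$. Plancherel's identity and Minkowski's inequality give \eqref{smooth}.

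For \eqref{gain} take $s=0$. Since $\iint\p_tq\,z^2=-2\iint qzz_t$, it is enough to bound the integral in $\lambda$ of $|\sum\tau_nJ_n|$, where $J_n=\im\int\overline{z_n}h_n\,dx$. As $q$ is real, $\sum J_n=0$. Hence
\[
\sum_n\tau_nJ_n=\omega\sum_{n\ne1}(n-1)J_n,
\]
and the only harmonic that can reach the threshold has dropped out.

Let $\mathcal R_n^0$ be convolution with the real part of the kernel of $\mathcal R_n$. Formula \eqref{rep} also holds with $\mathcal R_n^0$, and this operator is symmetric. Thus $J_n=\im\int\overline{F_n}\,\mathcal R^0_nh_n$. For $n\ne1$ we have $|n-1|/|\kappa_n|\le C/\e$, so $F^1$ contributes at most $C\e^{-1}\|F^1\|_1\|z\|_*$.

The support of $F^0$ lies at distance at least $B/2$ from that of $h$. On it we have
\[
|\mathcal R_n^0h_n|\le Ck_n^{-1}\max_\pm|\widehat{h_n}(\pm k_n)|\quad(|n|\ge2),\qquad
|\mathcal R^0_nh_n|\le\e^4\|h_n\|_{L^1}\quad(n=0,-1),
\]
the latter because $\kappa_0,\kappa_{-1}\ge\e$. By \eqref{high2}, $F^0$ contributes at most $C\|F^0\|_1(\e\|F\|_1+\e^4\|z\|_*)$. Proposition \ref{resolvent} and Young's inequality give
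\[
\Big|\sum\tau_nJ_n\Big|\le C\e\|F^0\|_1^2+K\big(\|F^1\|_1^2+|\varpi_\lambda(z)|^2\big).
\]
Integration in $\lambda$ completes the proof.
\end{proof}

The last linear estimate bounds the flow over one time step.

\begin{proposition}\label{step}
Fix $m\ge1$ and let $S=\e^{-m}$. For small $\e$, every finite energy solution of $Lw=0$ satisfies
\[
\|(w,w_t)(t)\|_\cE\le K\big(\|(w,w_t)(t_0)\|_\cE+S^2|\varpi[w](t_0)|\big),\qquad t_0\le t\le t_0+2S,
\]
where the exponent in $K$ does not depend on $m$.
\end{proposition}

\begin{proof}
The estimate \eqref{smooth} is unchanged by a shift of the phase of $q$, so we write $t_0=0$. Put $s=1/S$ and $E_0=\|(w,w_t)(0)\|_\cE^2$. By \eqref{dflow},
\begin{equation}\label{nil}
\tfrac d{dt}\varpi[w]=\mathsf V\varpi[w]+O\big(Kr\|w\|_{L^2(|x|\le B)}\big),\qquad\mathsf V=(-\p_jV_i)_{j,i},\quad\mathsf V^2=0 .
\end{equation}

We first exclude fast growth. By Duhamel's formula, the period map of $L$ on $\cE$ differs from the free unitary one by a compact operator of norm $O(\e)$. Its spectrum outside the unit disc therefore consists of eigenvalues. Each gives a solution $\sum z_ne^{i\tau_nt}$ with $0\ne z\in\ell^2H^1$, $\mathcal L_\lambda z=0$ and $-C\e\le\im\lambda<0$. If $\im\lambda\le-s/2$, then \eqref{nil} gives $|\varpi_\lambda(z)|\le KS^2r\|z\|_*$, which contradicts Proposition \ref{resolvent}. By the spectral radius formula, $e^{-st}(w,w_t)\in L^2(\R_+;\cE)$.

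Next we construct $w^0$ of bounded energy, with the same data as $w$, such that $F=(\p_t^2-\p_x^2+1)w^0$ is supported in $|x|\le4$ and
\begin{equation}\label{w0}
\|F\|^2_{L^2_{t,x}}+\|(w^0,w_t^0)\|^2_{L^2_tL^2(|x|\le B)}\le KE_0 .
\end{equation}
Split the data smoothly into pieces supported in $|x|\le2$, $x\ge1$ and $x\le-1$. For the first piece take the free solution times $\chi(t)$. Extend the second piece as an odd function. Its free evolution is
\[
\tilde w=\sum_\pm\int_0^\infty e^{\pm it\langle\xi\rangle}\sin(x\xi)\,b_\pm(\xi)\,d\xi,\qquad\langle\xi\rangle=\sqrt{1+\xi^2},\quad\|\langle\xi\rangle b_\pm\|_{L^2}^2\le CE_0 .
\]
Plancherel's identity in $t$ gives $\|(\tilde w,\tilde w_t,\tilde w_x)(\cdot,x)\|^2_{L^2_t}\le C\langle x\rangle E_0$. We multiply $\tilde w$ by a smooth function equal to $0$ for $x\le0$ and to $1$ for $x\ge1$. The third piece is symmetric, and \eqref{w0} follows.

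Apply \eqref{smooth} to $z=(w-w^0)\mathbf 1_{t\ge0}$, for which $Lz=-(F+qw^0)\mathbf 1_{t\ge0}$. Let $\mathfrak w=\|e^{-st}w\|_{L^2(\R_+\times[-B,B])}$. Using \eqref{w0} and \eqref{nil} we get
\[
\mathfrak w\le K\big(E_0^{1/2}+S^2|\varpi[w](0)|+S^2r\,\mathfrak w\big).
\]
The last term is absorbed. The conclusion follows from $\frac d{dt}\int(w_t^2+w_x^2+(1+q)w^2)=\int\p_tq\,w^2$.
\end{proof}

\section{Almost conserved quantities}\label{S4}

We introduce a length, a time step and a size:
\[
A=\e^{-m_0},\qquad S=A^{10},\qquad\eta=S^{-10}.
\]
The exponents in the constants $K$ below do not depend on $m_0$. We fix the absolute constant $m_0$ so large that $B$ and all these constants are at most $A^{1/10}$. We assume $\delta\le\eta^2$.

By \eqref{sympl} and the implicit function theorem, as long as $\bu$ stays within $1/K$ of the set of all $\bP_{(\e,0,\theta,y)}$, there is a $C^1$ path $p(t)$ with
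\begin{equation}\label{orth}
\bu=\bP_p+\bw,\qquad\Omega(\bw,\p_j\bP_p)=0\quad(j=1,\dots,4),
\end{equation}
and $\|\bw(0)\|_\cE+|p(0)-(\e,0,0,0)|\le K\delta$. Let $w=u-\Phi_p$ be the first component of $\bw$, and put
\[
E(t)=\|(w,w_t)\|_\cE^2,\qquad\ell(t)=\|(w,w_t)\|_{\cE(|x-y(t)|\le B)},\qquad\mathbf m=\dot p-V(p).
\]
Throughout this section we suppose that
\begin{equation}\label{boot}
\sup_{[0,T]}\big(\|\bw\|_\cE+|\alpha-\e|+|v|\big)+\|\ell\|_{L^2(0,T)}\le\eta .
\end{equation}

\begin{lemma}\label{modulation}
We have
\[
|\mathbf m|+|\dot{\mathbf m}|+\|\bw-(w,w_t)\|_\cE\le K(\ell^2+r),\qquad E\le C\eta^2 .
\]
Moreover, with $q_p=f'(\Phi_p)$,
\begin{equation}\label{weq}
w_{tt}-w_{xx}+w+f(w)+q_pw=G,\qquad\|G\|_{L^2}\le K(\ell^2+r),
\end{equation}
and $G$ is supported in $|x-y|\le B$.
\end{lemma}

\begin{proof}
Let $\mathsf n=f(\Phi_p+w)-f(\Phi_p)-q_pw$. By \eqref{flow},
\[
\dot\bw=D\mathcal X(\bP_p)\bw-(0,\mathsf n+R_p)-\mathbf m\cdot\p_p\bP_p .
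\]
Differentiating \eqref{orth} and using \eqref{dflow}, we find
\[
\sum_i\mathbf m_i\big[\Omega(\p_i\bP_p,\p_j\bP_p)-\Omega(\bw,\p_i\p_j\bP_p)\big]=\int(\mathsf n+R_p)\p_j\Phi_p+\int w\,\p_jR_p .
\]
The inverse of the matrix on the left is bounded by $K$. The right side is $O(K(\|w\|^2_{L^2(|x-y|\le B)}+r))$. This bounds $\mathbf m$, and hence $\bw-(w,w_t)=(0,\mathbf m\cdot\p_p\Phi_p)$ and $E$. The time derivative of the matrix is $O(K)$, and that of the right side is $O(K(\ell^2+r))$. This bounds $\dot{\mathbf m}$. Finally, $G$ equals $f(w)-\mathsf n-R_p$ plus terms containing a factor $\mathbf m$ or $\dot{\mathbf m}$ and a derivative of $\Phi_p$. It vanishes for $|x-y|>B$.
\end{proof}

The bound on $\mathbf m$ cannot be integrated over times much longer than $1/r$. We control the parameters through the conservation laws instead.

\begin{lemma}\label{curve}
We have $|\alpha-\e|+|v|\le K(\delta+E+r)$. Moreover, there is a function $\tilde y$ on $[0,T]$, with Lipschitz derivative $c$, such that
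\[
|\tilde y-y|\le2,\qquad|c|\le K\eta,\qquad|\dot c|\le K(\ell^2+r^2).
\]
\end{lemma}

\begin{proof}
Let $\cI=(H,P)$ and $\cI_0(\alpha,v)=\cI(\bP_{(\alpha,v,0,0)})$. By \eqref{flow} and translation invariance, $\p_\theta\cI(\bP_p)=O(Kr)$. Hence $\cI(\bP_p)=\cI_0(\alpha,v)+O(Kr)$. By \eqref{flow} and \eqref{orth}, $d\cI(\bP_p)\bw=O(Kr)$. Expanding the conserved quantity $\cI(\bP_p+\bw)$, we obtain
\[
\cI_0(\alpha,v)=\cI(\bu_0)-\cI(w,w_t)+O(K(\ell^2+r)).
\]
By \eqref{sympl} and parity, the Jacobian of $\cI_0$ at $(\e,0)$ has an inverse bounded by $K$. So $\cI_0$ has a smooth $K$-Lipschitz local inverse on a ball of radius $1/K$. The first assertion follows.

Let $c_0(t)$ be the second component of $\cI_0^{-1}(\cI(\bu_0)-\cI(w,w_t))$. Then $|c_0|\le K\eta$, and \eqref{weq} gives $|\dot c_0|\le K(\ell^2+r^2)$. We can write $\dot y=v+\mathbf m_4=c_0+b_1+b_2$, with $|b_1|\le K\ell^2$ and $|b_2|\le r_1:=Kr$. Extend $b_2$ by zero to $t<0$, and define
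\[
c(t)=c_0(t)+r_1\int_{t-1/r_1}^tb_2,\qquad\tilde y(t)=y(0)+\int_0^tc .
\]
Then $|c-c_0|\le r_1$, $|\dot c-\dot c_0|\le2r_1^2$ and $|\tilde y-y|\le K\eta^2+1$.
\end{proof}

From now on all weights are evaluated at $x-\tilde y(t)$. Let $\zeta=\sech(\cdot/A)$ and
\[
\cD(t)=\int\zeta^4\big(A^{-1}w_x^2+A^{-3}(w^2+w_t^2)\big)dx\le E(t).
\]

\begin{lemma}\label{virial}
There is a Lipschitz function $\mathcal J(t)$ with $|\mathcal J|\le CE$ and $\cD\le\dot{\mathcal J}+KA^{-1}(\ell^2+r^2)$.
\end{lemma}

\begin{proof}
Write $P_1\preceq P_2$ if $P_1\le P_2+\dot{\mathcal J}+KA^{-1}(\ell^2+r^2)$ for some $\mathcal J$ with $|\mathcal J|\le CE$. Write $P_1\approx P_2$ if this holds in both directions. By Lemma \ref{curve}, $|\dot c|E\approx0$. Hence these relations may be multiplied by smooth positive functions of $c$, and a smooth function of $c$ times $\dot{\mathcal J}$ is $\approx0$.

Let $\p_c=(1-c^2)^{-1}(\p_x+c\p_t)$ and $\Box=\p_t^2-\p_x^2$. For a weight $b$ we have $\p_cb=b'$, and so
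\begin{equation}\label{ibp}
\int b\,\p_c\phi\approx-\int b'\phi\quad\text{if }\int|b\phi|\le CE,\qquad\quad
\int b\,\Box(w^2)\approx-(1-c^2)\int b''w^2 ,
\end{equation}
the latter for smooth $b$ with $b,b',b''$ bounded.

Put $\tilde G=G-q_pw$, $\mathsf p=w_tw_x$, $\mathsf e=\frac12(w_t^2+w_x^2)+W(w)$ and $\mathsf s=\mathsf e-2W(w)$. By \eqref{weq}, $\mathsf e_t=\mathsf p_x+\tilde Gw_t$ and $\mathsf p_t=\mathsf s_x+\tilde Gw_x$. Let $a=\tanh(\cdot/A)$, so that $a'=\zeta^2/A$. On the support of $\tilde G$ we have $|a|+a'\le K/A$. Differentiating $\int a(\mathsf p+c\mathsf e)$ in time therefore gives $\int a'(\mathsf s+2c\mathsf p+c^2\mathsf e)\approx0$. Next,
\[
\mathsf s+2c\mathsf p+c^2\mathsf e=(1-c^2)^2(\p_cw)^2+(1-c^2)\Big[\tfrac14\Box(w^2)+\tfrac12wW'(w)-W(w)-\tfrac12w\tilde G\Big].
\]
With \eqref{ibp} this gives $\int[a'(\p_cw)^2-\frac14a'''w^2]\preceq C\int a'|w|^3$. Set $\tilde w=\zeta w$. Since $(\log\zeta)''=-\zeta^2/A^2$, a further use of \eqref{ibp} yields
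\begin{equation}\label{v1}
\frac1A\int(\p_c\tilde w)^2-\frac1{2A^3}\int\zeta^2\tilde w^2\preceq\frac CA\int\zeta^2|w|^3 .
\end{equation}

For the negative term take $b=(\log(4-3e^{-2|\cdot|/A}))'$. It satisfies $b'+b^2\le-\frac3{4A^2}\zeta^2+\frac{12}A\delta_0$, where $\delta_0$ is the Dirac mass. We expand $\int(\p_c\tilde w-b\tilde w)^2\ge0$ and use $w(t,\tilde y)^2\le C\ell^2$. This gives
\begin{equation}\label{v2}
\frac3{4A^2}\int\zeta^2\tilde w^2\preceq\int(\p_c\tilde w)^2 .
\end{equation}
For the cubic term we follow \cite{KMM2}. With $b=A\sinh(\cdot/A)$ and $\phi=|\tilde w|^3$ in \eqref{ibp},
\begin{equation}\label{v3}
\int\zeta^2|w|^3\preceq3A\int\zeta w^2|\p_c\tilde w|\le\frac12\int\zeta^2|w|^3+CA^2\eta\int(\p_c\tilde w)^2 .
\end{equation}
We combine \eqref{v1}--\eqref{v3} with $\zeta^2|\p_cw|\le|\p_c\tilde w|+A^{-1}\zeta|\tilde w|$ to get
\[
\int\zeta^4\big(A^{-1}(\p_cw)^2+A^{-3}w^2\big)\preceq0 .
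\]
Finally, the second relation in \eqref{ibp} with $b=A^{-3}\zeta^4$ gives $A^{-3}\int\zeta^4w_t^2\preceq CA^{-3}\int\zeta^4(w_x^2+w^2)$. Since $w_x^2\le2(\p_cw)^2+2c^2w_t^2$ and $cA$ is small, we conclude that $\cD\preceq0$.
\end{proof}

We can now define the almost conserved quantity. Choose an even $\varphi\in C_0^\infty((-1,1))$, nonnegative and nonincreasing on $[0,1]$, with $\sum_j\varphi(t-j)^2=1$. Put $\varphi_j(t)=\varphi(t/S-j)$ and
\[
\mathsf A_n=\int_{nS}^{(n+1)S}(\varphi_{n+1}^2)'\,E\,dt,\qquad\mathsf E=\sup_{[0,T]}E .
\]
Thus $\mathsf A_n$ is an average of $E$ over $[nS,(n+1)S]$.

\begin{proposition}\label{ACL}
If $n\ge1$ and $(n+1)S\le T$, then
\[
\mathsf A_n\le C\mathsf A_0+K(A^{-1}\mathsf E+AnSr^2),\qquad
\int_S^{nS}\ell^2\le K(\mathsf A_0+A^{-1}\mathsf E+AnSr^2).
\]
\end{proposition}

\begin{proof}
Let $\psi=\sum_{j=1}^n\varphi_j^2$, which equals $1$ on $[S,nS]$. Set
\[
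\mathsf D=\int\psi\cD,\qquad\mathsf X=\int\psi\ell^2,\qquad\mathsf N=A^{-1}(\mathsf D+\mathsf E)+AnSr^2 .
\]
On $I_j=[(j-1)S,(j+1)S]$ we freeze the parameters. Let $y_j=y(jS)$ and
\[
p^j(t)=\big(\e,0,\theta(jS)+\omega(t-jS),y_j\big).
\]
By \eqref{boot} and Lemma \ref{modulation}, $|p-p^j|+|\dot p-\dot p^j|\le KS\eta$ on $I_j$. Let $L_j$ and $\varpi_j$ be the corresponding translates of $L$ and $\varpi$. Put $\chi_j=\chi((x-y_j)/A)$ and $z^j=\varphi_j\chi_jw$. By \eqref{weq}, $L_jz^j=F_j^0+F^1_j$, where
\begin{align*}
F_j^0&=-\varphi_j(2\chi_j'w_x+\chi_j''w),\\
F_j^1&=\chi_j(2\varphi_j'w_t+\varphi_j''w)+\varphi_j\chi_j\big(G-f(w)+(q_{p^j}-q_p)w\big).
\end{align*}

The function $F_j^0$ is supported in $A\le|x-y_j|\le2A$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{F0}
\sum_j\|F^0_j\|^2_{L^1_xL^2_t}\le C\mathsf D .
\end{equation}
The $\cE$-norm of $(w,w_t)$ on $|x-y_j|\le2A$ is at most $C(A^3\cD)^{1/2}$, and $S\eta\le1/S$. By \eqref{orth} and Lemma \ref{modulation}, on $I_j$ we therefore have
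\[
\|F_j^1(t)\|_{L^2}+|\varpi_j[z^j](t)|\le K\big(S^{-1}(A^3\cD)^{1/2}+r\big).
\]
Since $\int_0^{(n+1)S}\cD\le\mathsf D+2S\mathsf E$, it follows that
\begin{equation}\label{F1}
\sum_j\big(\|F_j^1\|^2_{L^1_xL^2_t}+\|\varpi_j[z^j]\|_{L^2}^2\big)\le KA^4S^{-2}(\mathsf D+S\mathsf E)+KAnSr^2\le K\mathsf N .
\end{equation}

We apply \eqref{smooth} with $s=0$ to each $z^j$ and sum. The term $\varphi_j'w$ in $\p_tz^j$ is bounded as in \eqref{F1}. We obtain
\begin{equation}\label{X}
\mathsf X\le K(\mathsf D+\mathsf N),
\end{equation}
and in particular $A^{-1}\mathsf X\le K\mathsf N$. Integrating Lemma \ref{virial} against $\psi$ then gives
\begin{equation}\label{D}
\mathsf D\le C(\mathsf A_0+\mathsf A_n)+K\mathsf N .
\end{equation}

It remains to bound the energy. The quantity $\tilde E=H(w,w_t)+\frac12\int q_pw^2$ lies between $E/4$ and $E$. By \eqref{weq}, on $I_j$,
\[
\frac{d\tilde E}{dt}=\frac12\int\p_tq_p\,w^2+\int Gw_t=\frac12\int\p_tq_{p^j}\,w^2+O\big(KA^{-1}\ell^2+KAr^2\big).
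\]
Multiply by $\varphi_j^2$, integrate, and sum in $j$. The main terms are $\frac12\iint\p_tq_{p^j}(z^j)^2$. By \eqref{gain}, \eqref{F0} and \eqref{F1},
\begin{equation}\label{An}
\mathsf A_n\le4\mathsf A_0+C\e\mathsf D+K\mathsf N .
\end{equation}
The constants $C$ in \eqref{D} and \eqref{An} do not depend on $\e$. For small $\e$ these inequalities give $\mathsf A_n+\mathsf D\le C\mathsf A_0+K\mathsf N$. We absorb the term $KA^{-1}\mathsf D$ and use \eqref{X} to finish.
\end{proof}

\section{Exponentially long stability - Proof of Theorem \ref{main}}\label{S5}

We pass from the averages $\mathsf A_n$ to pointwise bounds by means of Proposition \ref{step}, and then close the bootstrap.

\begin{proof}[Proof of Theorem \ref{main}]
Define $N=100m_0$, so that $\e^N=\eta$ and $\delta\le\eta^2$. The bound \eqref{boot} holds for small $T$. Suppose that it holds for some $T\le e^{\beta/\e}$.

\smallskip\noindent
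\textbf{One time step.} Let $0\le t_0\le t\le\min(t_0+2S,T)$. Freeze the parameters at $t_0$, as in the proof of Proposition \ref{ACL}. For the corresponding translates of $L$ and $\varpi$, Lemma \ref{modulation} and \eqref{orth} give
\[
\|Lw(t)\|_{L^2}\le K\big(S\eta E(t)^{1/2}+r\big),\qquad|\varpi[w](t_0)|\le K\big(\eta E(t_0)^{1/2}+r\big).
\]
By Proposition \ref{step}, the propagator of $L$ has norm at most $KS^2$ on this interval. We use this bound for the Duhamel term and the proposition itself for the data. The result is
\[
\sup_tE(t)^{1/2}\le KE(t_0)^{1/2}+KS^3\big(S\eta\sup_tE(t)^{1/2}+r\big).
\]
As $KS^4\eta$ is small, we get
\begin{equation}\label{one}
E(t)\le KE(t_0)+KS^6r^2 .
\end{equation}
Since $E(0)\le K(\delta^2+r^2)$, it follows that $E\le K\delta^2+KS^6r^2$ on $[0,\min(2S,T)]$. If $T\ge2S$, the same bound holds for $\mathsf A_0$.

\smallskip\noindent
\textbf{Extension to $[0,T]$.} Let $t\le T$ lie in $[(n+1)S,(n+2)S]$ with $n\ge1$. Averaging \eqref{one} over $t_0\in[nS,(n+1)S]$ gives $E(t)\le K\mathsf A_n+KS^6r^2$. By Proposition \ref{ACL},
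\[
\mathsf E\le K\delta^2+KA^{-1}\mathsf E+KS^6(1+T)r^2 .
\]
The middle term is absorbed. For the largest admissible $n$, the part of $[0,T]$ outside $[S,nS]$ has length at most $3S$, and $\ell^2\le\mathsf E$ there. If there is no admissible $n$, then $T<2S$. In either case, Proposition \ref{ACL} and the bound on $\mathsf E$ give
\[
\mathsf E+\int_0^T\ell^2\le KS^7\big(\delta^2+(1+T)r^2\big).
\]

\smallskip\noindent
\textbf{Conclusion.} By Lemmas \ref{modulation} and \ref{curve}, the left sides of \eqref{boot} and \eqref{main-est} are both at most
\[
S^5\big(\delta+\sqrt{1+T}\,r\big)\le S^5\big(\eta^2+2e^{-(2\sigma k-\beta)/(2\e)}\big).
\]
Since $2\sigma k>\beta$, this is less than $\eta/2$ for small $\e$. By continuity, \eqref{orth} and \eqref{boot} persist up to $T=e^{\beta/\e}$. As $S^5\le\e^{-N}$, the estimate \eqref{main-est} follows.
\end{proof}

\end{document}
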